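\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\hRic}{\widehat{\operatorname{Ric}}}
\newcommand{\hn}{\hat\nabla}

\begin{document}

\title[Complete conformal metrics near arbitrary boundaries]
{Asymptotic behavior of complete conformal metrics near arbitrary boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The asymptotic behavior of singular Yamabe metrics of negative scalar curvature is known near smooth boundaries, corners and cones. We study it with no regularity assumption on the boundary, in every dimension and codimension. Up to a set of zero $k$-dimensional Hausdorff measure, the points where the boundary has a tangent $k$-plane are exactly the endpoints of the rays along which the metric converges to $\mathbb H^{k+1}\times\mathbb S^{n-k-1}$ and the covariant derivative of its Ricci tensor is square integrable. We also prove that an Ahlfors regular set is uniformly rectifiable if and only if the singular Yamabe metric of its complement satisfies the corresponding Carleson estimate. The background metric need not be conformally flat.
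\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge3$, with scalar curvature $S_g$, and let $\Omega$ be a nonempty proper open subset of $M$. The singular Yamabe problem of negative curvature asks for a positive function $u$ such that
\begin{align}
\label{eq-u}&\Delta u-\frac{n-2}{4(n-1)}S_gu=\frac14n(n-2)u^{\frac{n+2}{n-2}}\quad\text{in }\Omega,\\
\label{eq-complete}&\hat g=u^{\frac4{n-2}}g\quad\text{is complete on each component of }\Omega.
\end{align}
Equation \eqref{eq-u} says that $\hat g$ has scalar curvature $-n(n-1)$. With $v=u^{-2/(n-2)}$, so that $\hat g=v^{-2}g$, it reads
\begin{equation}\label{eq-v}
|\nabla v|^2-\frac2nv\Delta v-\frac{S_g}{n(n-1)}v^2=1.
\end{equation}
For smooth domains the problem was solved by Loewner and Nirenberg \cite{LN} and by Aviles and McOwen \cite{AM}. For a general $\Omega$, the solutions on a smooth exhaustion decrease to the \emph{maximal solution} of \eqref{eq-u}, which dominates every nonnegative subsolution. If \eqref{eq-u}--\eqref{eq-complete} has a solution at all, then the maximal solution is one. Labutin \cite{Lab} characterized the subsets of the sphere for which this happens.

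The basic examples in $\R^n$ are as follows. Let $\Pi$ be a $k$-plane, where
\begin{equation}\label{eq-k}
\frac{n-2}2<k\le n-1,\qquad\text{and set}\quad c_k=\Big(\frac n{2k+2-n}\Big)^{1/2}.
\end{equation}
Let $V$ be a component of $\R^n\setminus\Pi$. Then $u_V=(c_k\dist(\cdot,\Pi))^{-(n-2)/2}$ is a solution in $V$. Its metric is the locally symmetric space
\[
X_k=\big(\mathbb H^{k+1}\times\mathbb S^{n-k-1},\ c_k^{-2}(g_{\mathbb H}+g_{\mathbb S})\big),\qquad X_{n-1}=\mathbb H^n.
\]

Let $d$ be the distance to $\partial\Omega$. Near a smooth hypersurface, Loewner and Nirenberg proved that $d^{\frac{n-2}2}u\to1$. Andersson, Chru\'sciel and Friedrich \cite{ACF} and Mazzeo \cite{Maz} obtained full expansions, and \cite{Maz} also treats smooth submanifolds of dimension $k$, where the model is $X_k$. These expansions underlie the geometric applications of the metric, such as volume renormalization \cite{Gra}.

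We next recall what is known for singular boundaries. Finn \cite{Finn} studied stratified sets. Han and Shen \cite{HS} showed that, where finitely many hypersurfaces meet, $u$ is approximated by the solution in the tangent cone. Han, Jiang and Shen \cite{HJS} found expansions at conical points. Shen and Wang \cite{SW} proved sharp estimates at corners and cones for backgrounds that are not conformally flat. In each of these works the local structure of the boundary is prescribed.

In this paper we prescribe nothing. We ask at which points of an arbitrary boundary the behavior found by Loewner and Nirenberg persists, and whether that behavior in turn forces regularity of the boundary. Our only hypothesis is that the metric exists.

\begin{assumption}\label{assumption}
$\Omega$ is an open subset of $M$ on which \eqref{eq-u}--\eqref{eq-complete} is solvable, $u$ is the maximal solution, and $\hat g=v^{-2}g$ is its metric.
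\end{assumption}

Bounded subsets of $\R^n$ are included, since they embed in a flat torus. We compare two subsets of $\partial\Omega$. The first depends only on the set $\Omega$. We call $\xi\in\partial\Omega$ a \emph{$k$-tangent point}, and write $\xi\in\mathcal T_k$, if there are a $k$-dimensional subspace $\Pi\subset T_\xi M$ and a component $V$ of $T_\xi M\setminus\Pi$ such that, for every $\theta\in(0,1)$,
\begin{equation}\label{eq-cone}
\exp_\xi y\in\Omega\quad\text{for all sufficiently small }y\in V\text{ with }\dist(y,\Pi)>\theta|y|.
\end{equation}
For $k=n-1$ this means that $\Omega$ has an inner tangent plane at $\xi$.

The second is defined by the intrinsic geometry of $\hat g$. A \emph{ray} is a curve $\gamma:[0,\infty)\to\Omega$, parametrized by $\hat g$-arclength, with $\dist_{\hat g}(\gamma(s),\gamma(t))\ge|s-t|/\Lambda-\Lambda$ for some $\Lambda\geq1$. Let $N_R(\gamma)$ be its $R$-neighborhood in the metric $\hat g$. We call $\gamma$ \emph{regular} if
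\begin{equation}\label{eq-regular}
\sup_{N_R(\gamma)}|\hRic|_{\hat g}+\int_{N_R(\gamma)}|\hn\hRic|_{\hat g}^2\,dV_{\hat g}<\infty\quad\text{for every }R>0.
\end{equation}
It has \emph{type $k$} if the pointed manifolds $(\Omega,\hat g,\gamma(s))$ converge smoothly to $X_k$ as $s\to\infty$. Let $\mathcal R_k$ be the set of endpoints of regular rays of type $k$.

The following theorem is the main result.

\begin{theorem}\label{thm-main}
Let $\Omega$ and $u$ be as in Assumption \ref{assumption}, and let $k$ be an integer satisfying \eqref{eq-k}. Then
\[
\HH^k(\mathcal T_k\setminus\mathcal R_k)=\HH^k(\mathcal R_k\setminus\mathcal T_k)=0.
\]
In particular, $\mathcal R_k$ is countably $k$-rectifiable. Moreover, at $\HH^k$-almost every $\xi\in\mathcal T_k$ the short normal segments in $V$ are regular rays of type $k$, and
\begin{equation}\label{eq-tangent-approx}
\frac{u(\exp_\xi y)}{u_V(y)}\to1\quad\text{as }y\to0\text{ in each of the cones \eqref{eq-cone}}.
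\end{equation}
\end{theorem}

No density, topological or measure hypothesis is made on $\partial\Omega$. It may have pieces of different dimensions, and it need not have $\sigma$-finite $\HH^k$-measure. Convergence to $X_k$ without the integrability in \eqref{eq-regular} would not suffice; see Remark \ref{rmk-snowflake}. Theorem \ref{thm-main} is an almost everywhere statement, so it complements the rates at individual corners in \cite{HS,SW} and does not contain them.

Along every single ray, condition \eqref{eq-regular} can be tested on one scalar function.

\begin{theorem}\label{thm-ray}
Let $\Omega$ and $u$ be as in Assumption \ref{assumption}. A ray $\gamma$ is regular if and only if there is a constant $c\ge0$ such that
\begin{equation}\label{eq-scalar}
\sup_{N_R(\gamma)}|\nabla v|+\int_{N_R(\gamma)}(|\nabla v|^2-c^2)^2\,dV_{\hat g}<\infty\quad\text{for every }R>0.
\end{equation}
In this case $c=c_k$ for an integer $k$ satisfying \eqref{eq-k}, the ray has type $k$ and converges to a point of $\partial\Omega$, and
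\[
d^{\frac{n-2}2}u\to\Big(\frac{2k+2-n}n\Big)^{\frac{n-2}4}\quad\text{at infinity in each }N_R(\gamma).
\]
\end{theorem}

There is also a scale invariant form of Theorem \ref{thm-main}. Ahlfors regularity and uniform rectifiability are recalled in Section \ref{sec-pre}.

\begin{theorem}\label{thm-UR}
Let $F\subset M$ be a compact Ahlfors $k$-regular set, where $k$ is a real number satisfying \eqref{eq-k}. Then $\Omega=M\setminus F$ satisfies Assumption \ref{assumption}. Consider the Carleson condition
\begin{equation}\label{eq-carleson}
\sup_{\xi\in F,\ 0<r<1}\ r^{-k}\int_{B(\xi,r)\cap\Omega}\mathcal E\,d^{k-n}\,dV_g<\infty.
\end{equation}
The following are equivalent:
\begin{enumerate}
\item[(i)] $k$ is an integer and $F$ is uniformly rectifiable;
\item[(ii)] \eqref{eq-carleson} holds for $\mathcal E=|\hn\hRic|_{\hat g}^2$;
\item[(iii)] \eqref{eq-carleson} holds for $\mathcal E=(|\nabla v|^2-c^2)^2$, with some constant $c$.
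\end{enumerate}
\end{theorem}

In particular, (ii) and (iii) hold in every Lipschitz domain. In Euclidean space, the integral in (iii) bounds the area of the boundary with a sharp constant.

\begin{theorem}\label{thm-area}
Let $\Omega\subset\R^n$ be a bounded domain, and let $u>0$ solve \eqref{eq-u} for the Euclidean metric, with $u\to\infty$ at $\partial\Omega$. Let $\Per$ denote the perimeter and $\nabla_0^2v$ the trace-free Hessian. Then
\[
\Per(\Omega)+\int_\Omega v|\nabla_0^2v|^2\,dx\le\frac{n(n+2)}4\int_\Omega\frac{(|\nabla v|^2-1)^2}v\,dx,
\]
with equality if $\partial\Omega$ is smooth. The second term on the left vanishes only for balls.
\end{theorem}

Let us outline the proof of Theorem \ref{thm-main}. Barriers compare $\Omega$ with a model through the Hausdorff distance, and in higher dimensions the resulting errors need not be square summable over the scales, even for Lipschitz graphs. At tangent points we therefore use an integral estimate, with the weight $\dist(\cdot,\Pi)^k$, which is harmonic on $X_k$. In the converse direction nothing is known about $\partial\Omega$, and the approximating planes must be extracted from the solution. We first find a quantity that is constant on all Euclidean realizations of $X_k$, and use it to pass from \eqref{eq-regular} to \eqref{eq-scalar}. We then regard \eqref{eq-v} together with $|\nabla v|=c_k$ as an overdetermined system. The solutions of its linearization are harmonic normal displacements of the plane. This gives an improvement of flatness, and hence planes at all scales with square summable errors. The planes at nearby points are compatible because they approximate the same function $v$, and a theorem of Azzam and Tolsa \cite{AT} then gives rectifiability.

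These results have counterparts in complex analysis and in linear potential theory. In a simply connected plane domain, $\nabla^2_0v$ corresponds to the Schwarzian derivative of the Riemann map (see \cite{OS}). Bishop and Jones \cite{BJ} characterized angular derivatives almost everywhere by a square integral of the Schwarzian derivative, and tangent points of curves by a square sum of flatness numbers. Theorem \ref{thm-main} is an analogue for $n\geq3$, with $\hat g$ in place of the Riemann map. A different characterization of tangent points, in codimension one, is Carleson's $\varepsilon^2$-conjecture, proved in \cite{JTV,FTV}. For Ahlfors regular sets, David, Engelstein and Mayboroda \cite{DEM} characterized uniform rectifiability through the gradient of a regularized distance. Related results for Green functions of degenerate linear operators are in \cite{DM,DFM,FL}. Theorem \ref{thm-UR} is modeled on them, and our integral estimate follows the idea in \cite{DFM} of comparing a solution with a smooth distance by integration by parts. Improvement of flatness by compactness is a standard method in free boundary problems; see \cite{DeS}.

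Section \ref{sec-pre} collects facts on tangent points and rectifiability. Section \ref{sec-basic} contains bounds, rigidity and compactness for solutions. In Section \ref{sec-rays} we prove Theorem \ref{thm-ray}, in Section \ref{sec-integral} Theorems \ref{thm-UR} and \ref{thm-area}, and in Section \ref{sec-arbitrary} Theorem \ref{thm-main}.

\section{Preliminaries}\label{sec-pre}

We set $F=M\setminus\Omega$, so that $d=\dist(\cdot,F)$. A hat refers to $\hat g$; thus $\hat B_R(x)$ is a ball of $\hat g$. We write $a\approx b$ if $a/b$ lies between two positive constants. We embed $M$ isometrically in some $\R^N$. Then $\exp_\xi y=\xi+y+O(|y|^2)$, and small distances may be measured in either space. Given a $k$-plane in $\R^n$ and an origin on it, we write $y=(y',y'')$ for the tangential and normal components of $y$.

\textit{First}, we consider tangent points. We call $\xi\in\partial\Omega$ a \emph{$k$-cone point}, and write $\xi\in\mathcal C_k$, if \eqref{eq-cone} holds for some $\Pi$, $V$ and some $\theta<1$. The next lemma is classical.

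\begin{lemma}\label{lemma-cone}
The set $\mathcal C_k$ is a countable union of compact sets $T$, each contained in a $k$-dimensional Lipschitz graph in a coordinate chart. At $\HH^k$-almost every $\xi\in T$, the graph has a tangent plane $\Pi$, the set $T$ has density one in the graph, and $\xi$ is a $k$-tangent point with plane $\Pi$. If $k=n-1$, the component $V$ is the one above the graph.
\end{lemma}

\begin{proof}
Use countably many charts and rotations of them, and countably many cones $\mathcal C=\{|y'|<\theta|y''|,\ |y|<r\}$. If $k=n-1$, keep only the half $y''>0$. Then $\mathcal C_k$ is a countable union of compact sets $T\subset F$ of diameter less than $r$, with $\xi+\mathcal C\subset\Omega$ for all $\xi\in T$. The difference $y$ of two points of $T$ satisfies $\theta|y''|\le|y'|$, so $T$ lies in a Lipschitz graph.

At almost every $\xi\in T$ the graph is differentiable and $T$ has density one. There the dilations of $T$ about $\xi$ converge to the tangent plane $\Pi$. The dilated cones with vertices in $T$ then eventually cover each compact subset of $V$.
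\end{proof}

\begin{lemma}\label{lemma-planes}
Let $\Pi,\Pi'\subset\R^n$ be affine $k$-planes meeting $B_{10}(0)$. Suppose that $|\dist(\cdot,\Pi)-\dist(\cdot,\Pi')|\le a$ on a ball of radius $\theta$ in $B_{10}(0)$. Then the orthogonal projections onto $\Pi$ and $\Pi'$ differ by at most $C(n,\theta)a$ on $B_{10}(0)$.
\end{lemma}

\begin{proof}
The function $\frac12\dist(\cdot,\Pi)^2-\frac12\dist(\cdot,\Pi')^2$ is a quadratic polynomial, so its coefficients are $O(a)$. Its gradient is the difference of the projections.
\end{proof}

\textit{Second}, we state the results on rectifiability that we use. For a compact set $E\subset\R^N$ and an integer $k$, put
\[
\beta_E(\xi,r)^2=\inf_\Pi\ r^{-k-2}\int_{E\cap B(\xi,r)}\dist(y,\Pi)^2\,d\HH^k(y),
\]
where $\Pi$ runs over the affine $k$-planes.

\begin{theorem}[Azzam--Tolsa \cite{AT}]\label{thm-AT}
If $\HH^k(E)<\infty$ and $\int_0^1\beta_E(\xi,r)^2\,dr/r<\infty$ for $\HH^k$-almost every $\xi\in E$, then $E$ is $k$-rectifiable.
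\end{theorem}

We also need the theorem of Besicovitch and Davies \cite[Chapter 5]{Fal}: every Borel set of positive $\HH^k$-measure contains a compact set $E$ with $\HH^k(E)>0$ and $\HH^k(E\cap B(x,r))\le Cr^k$ for all balls.

A compact set $E$ is \emph{Ahlfors $k$-regular} if $\HH^k(E\cap B(\xi,r))\approx r^k$ for $\xi\in E$ and $0<r<1$. It is \emph{uniformly rectifiable} if, in addition, $k$ is an integer and a fixed proportion of each $E\cap B(\xi,r)$ lies in the image of a ball of radius $r$ in $\R^k$ under a map with a fixed Lipschitz constant. A pair $(\xi,r)$ is \emph{$\varepsilon$-flat} if there is a $k$-plane $\Pi$ such that each point of $E\cap B(\xi,r)$ is within $\varepsilon r$ of $\Pi$, and each point of $\Pi\cap B(\xi,r)$ is within $\varepsilon r$ of $E$. A function $\phi\geq0$ on $E\times(0,1)$ is \emph{Carleson} if
\[
\int_0^r\int_{E\cap B(\xi,r)}\phi(\eta,t)\,d\HH^k(\eta)\frac{dt}t\le Cr^k\quad\text{for }\xi\in E,\ 0<r<1.
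\]

\begin{theorem}[David--Semmes \cite{DS1,DS2}]\label{thm-DS}
Let $k$ be an integer and $E$ be Ahlfors $k$-regular. The following are equivalent: $E$ is uniformly rectifiable; $\beta_E^2$ is Carleson; for each $\varepsilon>0$ the indicator function of the pairs that are not $\varepsilon$-flat is Carleson.
\end{theorem}

\begin{remark}\label{rmk-simplex}
Let $E$ be Ahlfors $k$-regular and $\xi\in E$. Suppose that the mean square distances from $E\cap B(\xi,r)$ to a $k$-plane $\Pi$ and to an affine subspace $\Pi'$ are at most $(\beta r)^2$, with $\beta$ small. Then $\dist(y,\Pi')\le C\beta(r+|y-\xi|)$ for $y\in\Pi$. Indeed, half of $E\cap B(\xi,r)$ lies within $C\beta r$ of both. By Ahlfors regularity this half contains the vertices of a $k$-simplex of volume at least $r^k/C$.
\end{remark}

\section{Bounds, rigidity and compactness}\label{sec-basic}

In this section we establish the basic properties of solutions. We use the interior estimates for \eqref{eq-u} freely: if $v\approx r$ in $B(x,2r)\subset\Omega$, then $|\nabla^iv|\le C_ir^{1-i}$ in $B(x,r)$.

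\begin{lemma}\label{lemma-bounds}
Let $u$ be the maximal solution of \eqref{eq-u} in $\Omega$.
\begin{enumerate}
\item[(a)] If $u>0$, then $C^{-1}d\le v\le C$ in $\Omega$.
\item[(b)] Let $k>\frac{n-2}2$ and $\theta>0$. Suppose that $F\cap B(\xi,r)$ carries a measure $\mu$ of mass at least $\theta r^k$, with $\mu(B(x,t))\le t^k$ for all balls. If $r\le C^{-1}$, then $u\ge C^{-1}r^{-\frac{n-2}2}$ in $\Omega\cap B(\xi,r)$. Here $C$ depends only on $(M,g)$, $k$ and $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The lower bound for $v$ is the Keller--Osserman estimate. Let $u_j\downarrow u$ be the solutions on a smooth exhaustion. The function $w=\min\{u_j,1\}$, extended by $1$, satisfies $\Delta w\le Cw$ weakly on $M$. The weak Harnack inequality gives $C\inf w\ge\int_Mw\ge\int_\Omega\min\{u,1\}$. Hence $\inf u>0$.

(b) Put $w_\tau(x)=\int\dist(x,y)^{-\tau}d\mu(y)$ and take $\tau=k+\frac{n-2}2$. Since $\tau>n-2$, there are $r_0,c_0>0$ such that, if $r<r_0/4$,
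\[
\Delta w_\tau-|S_g|w_\tau\ge c_0w_{\tau+2}\quad\text{in }\Omega\cap B(\xi,r_0).
\]
As in Hedberg's inequality, splitting the integral at distance $t$ gives $w_\tau\le t^2w_{\tau+2}+Ct^{-\frac{n-2}2}$. Optimizing in $t$, we get $w_\tau^{\frac{n+2}{n-2}}\le Cw_{\tau+2}$. Therefore $c_1(w_\tau-(2/r_0)^\tau r^k)_+$ is a subsolution of \eqref{eq-u} for a small constant $c_1>0$. It vanishes near and outside $\partial B(\xi,r_0)$, and it is at most $u$ by maximality. Since $w_\tau\ge2^{-\tau}\theta r^{-\frac{n-2}2}$ in $B(\xi,r)$, the estimate follows for small $r$.
\end{proof}

Let $\hat A$ be the Schouten tensor of $\hat g$. Its trace is $-n/2$, and $(n-2)\hn\hat A=\hn\hRic$.

\begin{lemma}\label{lemma-rigid}
Let $v>0$ solve \eqref{eq-v} for the Euclidean metric in a domain $V\subset\R^n$, and let $\hat g$ be complete.
\begin{enumerate}
\item[(a)] If $|\nabla v|\equiv c$, then $c=c_k$ for an integer $k$ as in \eqref{eq-k}, $v=c_k\dist(\cdot,\Pi)$ for a $k$-plane $\Pi$, and $V$ is a component of $\R^n\setminus\Pi$.
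\item[(b)] If $\hn\hRic\equiv0$, then either $V$ and $v$ are as in (a), or $V$ is a ball with its hyperbolic metric.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Constants do not solve \eqref{eq-v}, so $c>0$. The function $\phi=v^2/(2c^2)$ satisfies
\[
|\nabla\phi|^2=2\phi,\qquad\Delta\phi=m:=1+\tfrac n2(1-c^{-2}).
\]
Applying $\Delta$ to the first equation gives $|\nabla^2\phi|^2=m$. Applying it again gives $\nabla^3\phi=0$. Thus $\phi$ is a quadratic polynomial with $|\nabla\phi|^2=2\phi$ on $\R^n$. Its Hessian is then an orthogonal projection of rank $m$, and its minimum is $0$. Hence $2\phi=\dist(\cdot,\Pi)^2$ for a plane of dimension $k=n-m\le n-1$, and $c^{-2}=(2k+2-n)/n$. Completeness determines $V$.

(b) Let $\lambda_i$ be the eigenvalues of $\hat A$. The sectional curvatures in an eigenbasis are $\lambda_i+\lambda_j$, and the Ricci identity gives $(\lambda_i+\lambda_j)(\lambda_i-\lambda_j)=0$. So the eigenvalues are $\pm c^2/2$ for some $c>0$. If $k+1$ of them are negative, the value of the trace gives \eqref{eq-k} and $c=c_k$. By the de Rham theorem, $V$ and $X_k$ have the same universal cover. By Liouville's theorem, two conformal immersions of this cover in $\mathbb S^n$ differ by a M\"obius map. So $(V,\hat g)$ is a component of the complement of a round $k$-sphere in $\R^n\cup\{\infty\}$, with its standard metric. Since $\infty\notin V$, the conclusion follows.
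\end{proof}

From now on Assumption \ref{assumption} is in force. Let $Y=-d\log v$, identified with a vector field by means of $\hat g$. Then $|Y|_{\hat g}=|\nabla v|$. The transformation law of the Schouten tensor is
\begin{equation}\label{eq-Y}
\hn Y=-Y\otimes Y+\tfrac12|Y|_{\hat g}^2\,\hat g-\hat A+A_g,\qquad|A_g|_{\hat g}\le Cv^2.
\end{equation}

\begin{lemma}\label{lemma-gradient}
If $|\hRic|_{\hat g}\le K$ in $\hat B_1(x)$, then $|\nabla v(x)|\le C$, where $C$ depends on $K$ but not on $x$.
\end{lemma}

\begin{proof}
Follow the integral curve of $-Y/|Y|_{\hat g}$ from $x$. By \eqref{eq-Y} and Lemma \ref{lemma-bounds}(a), $\frac d{ds}|Y|_{\hat g}\ge\frac12|Y|_{\hat g}^2-C$ for $s<1$. If $|Y(x)|_{\hat g}$ were large, then $|Y|_{\hat g}$ would blow up before $s=1$. This is impossible, since $\hat B_1(x)$ is relatively compact in $\Omega$.
\end{proof}

\begin{lemma}\label{lemma-compact}
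Suppose that $d(x_j)\to0$ and that $|\nabla v|\le C_R$ in $\hat B_R(x_j)$ for all $R$ and $j$. Then $v(x_j)\le Cd(x_j)$. Let $r_j\approx v(x_j)$ and $\dist(\xi_j,x_j)\le Cr_j$. Along a subsequence, $v(\exp_{\xi_j}r_jy)/r_j$ converges in $C^\infty_{\rm loc}(V)$, on some domain $V\subset\R^n$, to a Euclidean solution $v_\infty>0$ of \eqref{eq-v}. The metric of $v_\infty$ is complete on $V$ and is the smooth pointed limit of $(\Omega,\hat g,x_j)$.
\end{lemma}

\begin{proof}
Since $|Y|_{\hat g}\le C_R$, we have $v\approx v(x_j)$ in $\hat B_R(x_j)$, with constants depending on $R$. By completeness, a curve from $x\in\hat B_R(x_j)$ must leave $\hat B_1(x)$ before it reaches $F$. Hence $B(x,\theta_Rv(x_j))\subset\hat B_{R+1}(x_j)$ for some $\theta_R>0$. In particular $v(x_j)\le Cd(x_j)$, and $r_j\to0$.

Along a subsequence, the rescaled balls $\hat B_R(x_j)$, $R\in\mathbb N$, converge in the Hausdorff distance to compact connected sets $K_R$. Each $K_R$ lies in the interior of $K_{R+1}$. Put $V=\bigcup K_R$. The interior estimates give smooth convergence in $V$ along a further subsequence. A curve of length less than $R$ from the base point, in the limit metric, stays in $K_R$. So the limit metric is complete.
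\end{proof}

\section{Solutions along rays}\label{sec-rays}

In this section we study one ray $\gamma$ and prove Theorem \ref{thm-ray}. Constants may depend on $\gamma$ and $R$. A point lies in $\hat B_R(\gamma(s))$ only for a set of $s$ of bounded length, and a point of $N_R(\gamma)$ lies in $\hat B_{R+1}(\gamma(s))$ for a set of $s$ of length at least one. So a function $f\ge0$ is integrable over every $N_R(\gamma)$ if and only if $\int_0^\infty\int_{\hat B_R(\gamma(s))}f\,dV_{\hat g}\,ds<\infty$ for every $R$.

\begin{lemma}\label{lemma-landing}
Suppose that $\gamma$ satisfies \eqref{eq-regular} or \eqref{eq-scalar}. Then $\gamma$ has type $k$ for some $k$, and $c=c_k$ in the case of \eqref{eq-scalar}. There is $\sigma>0$ such that
\begin{equation}\label{eq-decay}
v(\gamma(s))\le Ce^{-\sigma(s-t)}v(\gamma(t))\quad\text{for }0\le t\le s.
\end{equation}
The ray converges to a point $\xi\in\partial\Omega$, and $v\approx d\approx\dist(\cdot,\xi)$ on $\gamma$.
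\end{lemma}

\begin{proof}
The ray leaves every compact subset of $\Omega$. By Lemma \ref{lemma-gradient}, in both cases Lemma \ref{lemma-compact} applies to $x_j=\gamma(s_j)$ for any $s_j\to\infty$. In particular $v\le Cd\to0$ along $\gamma$. The tails of the integral in \eqref{eq-regular} or \eqref{eq-scalar} tend to zero, so each limit is one of the solutions in Lemma \ref{lemma-rigid} and is isometric to some $X_k$. The eigenvalues of $\hat A$ at $\gamma(s)$ are continuous in $s$, so $k$ does not depend on the sequence.

We claim that there is $L$ such that, for all large $s$,
\begin{equation}\label{eq-convex}
\min\{v(\gamma(s-L)),v(\gamma(s+L))\}\le\tfrac12v(\gamma(s)).
\end{equation}
It suffices to prove this in each limit, with $\frac14$ in place of $\frac12$. There $\log v_\infty$ is a $c_k$-Lipschitz function of the hyperbolic factor alone. Along any geodesic of this factor, $1/v_\infty$ is a multiple of $e^{\pm c_ks}$ or of $\cosh(c_k(s-s_0))+\theta$, with $0\le\theta\le1$. So, from any point, it grows at least by the factor $\frac14e^{c_kl}$ over a length $l$ in one of the two directions. The curves $\gamma(s_j+\cdot)$ subconverge, and the limit projects to a quasigeodesic $\gamma_\infty$ in the hyperbolic factor. By the Morse lemma, $\gamma_\infty(0)$ is within a distance $C$, independent of $L$, of the segment from $\gamma_\infty(-L)$ to $\gamma_\infty(L)$. Its distance from both ends is at least $L/\Lambda-C$. This proves the claim for large $L$.

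Since $v\to0$ along $\gamma$, there is a large $s_0$ with $v(\gamma(s_0))\le v(\gamma(s_0-L))$. By \eqref{eq-convex} and induction, $v(\gamma(s_0+iL))\le\frac12v(\gamma(s_0+(i-1)L))$ for all $i\ge1$. As $\log v(\gamma(s))$ is Lipschitz, \eqref{eq-decay} follows. Hence the $g$-length of $\gamma|_{[s,\infty)}$ is at most $Cv(\gamma(s))$. So $\gamma$ has a limit $\xi$, and $\dist(\cdot,\xi)\le Cv\le Cd\le C\dist(\cdot,\xi)$ on $\gamma$.
\end{proof}

In the rest of this section we write $c=c_k$ and $p=|\nabla v|^2-c^2$.

\begin{prop}\label{prop-curvature}
A regular ray satisfies \eqref{eq-scalar}.
\end{prop}

\begin{proof}
In this proof all norms refer to $\hat g$, and we work in $\hat B_R(\gamma(s))$ with $s$ large. After rescaling by $r=v(\gamma(s))$, the metric $g$ is $O(r^2)$-close to the Euclidean metric in every $C^i$, and $\log(v/r)$ is bounded in every $C^i$. So the Weyl and Cotton tensors of $\hat g$, and their derivatives, are $O(v^2)$. Since $\hat A$ is divergence free, commuting derivatives gives $\hat\Delta\hat A=\hat A*\hat A+O(v^2)$, where $*$ denotes contractions. Differentiating, we get $\hat\Delta\hn\hat A=\hat A*\hn\hat A+O(v^2)$. The interior estimates for this linear system yield
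\[
\varepsilon(s):=\sup_{\hat B_R(\gamma(s))}\big(|\hn\hat A|+|\hn^2\hat A|+v^2\big)\le C\|\hn\hat A\|_{L^2(\hat B_{R+1}(\gamma(s)))}+Cv(\gamma(s))^2.
\]
Thus $\varepsilon\in L^2(ds)$.

The eigenvalues $\lambda_i$ of $\hat A$ tend to $\pm c^2/2$, and $k+1$ of them are negative. The Ricci identity gives $|\lambda_i^2-\lambda_j^2|\le C\varepsilon$. Since $\sum\lambda_i=-n/2$ and $2k+2\ne n$, we get $|\lambda_i|=c^2/2+O(\varepsilon)$. Let $H$ be the projection onto the sum of the negative eigenspaces. Then
\[
\hat A=\tfrac12c^2(I-2H)+O(\varepsilon),\qquad|\hn H|\le C\varepsilon.
\]
For a unit vector $\nu$, equation \eqref{eq-Y} becomes
\[
\hn_\nu Y=-\langle\nu,Y\rangle Y+\tfrac12p\,\nu+c^2H\nu+O(\varepsilon).
\]
Put $Z=Y-HY$. Since $p=|Y|^2-c^2$ and $Y$ is bounded,
\begin{align*}
\hn_\nu p&=-\langle\nu,Y\rangle p-2c^2\langle\nu,Z\rangle+O(\varepsilon),\\
\hn_\nu Z&=-\langle\nu,Y\rangle Z+\tfrac12p(\nu-H\nu)+O(\varepsilon).
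\end{align*}
Set $\kappa=(p^2+4c^2|Z|^2)^{1/2}$. The cross terms cancel in the derivative of $\kappa^2$, and $\hn_\nu\kappa^2=-2\langle\nu,Y\rangle\kappa^2+O(\varepsilon\kappa)$. Since $\hn_\nu v=-\langle\nu,Y\rangle v$, the locally Lipschitz function $\kappa/v$ satisfies
\[
|\hn(\kappa/v)|\le C\varepsilon/v.
\]
Integrate this along $\gamma$ from a fixed large $s_0$ to $s$, and then along geodesics in $\hat B_R(\gamma(s))$. By \eqref{eq-decay},
\[
\sup_{\hat B_R(\gamma(s))}|p|\le Ce^{-\sigma s}+C\varepsilon(s)+C\int_{s_0}^se^{-\sigma(s-t)}\varepsilon(t)\,dt.
\]
The right side is in $L^2(ds)$ by Young's inequality.
\end{proof}

Now let $\gamma$ satisfy \eqref{eq-scalar}, with endpoint $\xi$. Put $v_r(y)=v(\exp_\xi ry)/r$, and choose $s_r$ with $\dist(\gamma(s_r),\xi)=r$. By Lemma \ref{lemma-landing}, $|s_r-s_{\theta r}|$ is bounded for each fixed $\theta>0$. Apply Lemmas \ref{lemma-compact} and \ref{lemma-rigid}(a) at the points $\gamma(s_r)$. Every sequence $r\to0$ has a subsequence along which $v_r\to c\dist(\cdot,\Pi)$ in a component $V$ of $\R^n\setminus\Pi$. This component contains the limits of the rescaled points $\gamma(s_{\theta r})$, at which $|y|=\theta$ and $v_r\le C\theta$. Hence $0\in\Pi$.

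We can therefore choose subspaces $\Pi_r$, and components $V_r$ of their complements, such that
\begin{equation}\label{eq-qualitative}
v_r-c\dist(\cdot,\Pi_r)\to0\quad\text{in }C^\infty_{\rm loc}(V_r)\text{ as }r\to0,
\end{equation}
after $(\Pi_r,V_r)$ is rotated to a fixed position. For fixed $\theta$, the pairs $(\Pi_r,V_r)$ and $(\Pi_{\theta r},V_{\theta r})$ differ by $o(1)$. Compact subsets of $V_r$ correspond to sets at bounded $\hat g$-distance from $\gamma(s_r)$, and conversely.

We now make \eqref{eq-qualitative} quantitative. Fix $b\ge1$, and let $\lambda\in(0,1/8]$ be a constant depending only on $n$, to be chosen below. Put
\[
D_r=\{y\in V_r:|y'|\le b,\ 1\le|y''|\le2\},\qquad a(r)=\min_\Pi\sup_{D_r}|v_r-c\dist(\cdot,\Pi)|,
\]
where $\Pi$ runs over the affine $k$-planes. Let $\tilde\Pi_r$ be a minimizer. Then $a(r)\to0$, and $\tilde\Pi_r$ differs from $\Pi_r$ by $o(1)$ by Lemma \ref{lemma-planes}. Choose $R$ so large that $\{y\in V_r:|y'|\le2b,\ \lambda/8\le|y''|\le4\}$ corresponds to a subset of $\hat B_R(\gamma(s_r))$ for small $r$. Put
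\[
e(r)=r+\|p\|_{L^2(\hat B_R(\gamma(s_r)),\,dV_{\hat g})}.
\]
Since $v\approx r$ on this ball, the balls with $r=\lambda^j$ have bounded overlap. Hence $\sum_je(\lambda^j)^2<\infty$.

\begin{lemma}\label{lemma-improve}
Use coordinates $(y',y'')$ adapted to $\tilde\Pi_r$, centered at its point nearest to $0$, and put $t=|y''|$. If $k=n-1$, consider only the side given by $V_r$. Let $K'=\{|y'|\le b/4,\ 3\lambda/4\le t\le3/2\}$. Then, for all small $r$,
\begin{align}
\label{eq-C3}\|v_r-ct\|_{C^3(K')}&\le C(a(r)+e(r)),\\
\label{eq-improve}a(\lambda r)&\le\tfrac12a(r)+Ce(r).
\end{align}
\end{lemma}

\begin{proof}
In this proof $\nabla$ and $\Delta$ are Euclidean. Put $m=n-k$, $w=v_r-ct$ and $\Xi=\nabla v_r+c\nabla t$. By \eqref{eq-qualitative}, $\Xi\to2c\nabla t$ smoothly on $K^*=\{|y'|\le b,\ \lambda/4\le t\le3\}$. The rescaled background metric is Euclidean up to $O(r^2)$. So we have, on $K^*$,
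\begin{align}
\label{eq-transport}&\|\Xi\cdot\nabla w\|_{L^2(K^*)}=\big\||\nabla v_r|^2-c^2\big\|_{L^2(K^*)}\le Ce(r),\\
\label{eq-difference}&\Xi\cdot\nabla w-\frac2n\Big(v_r\Delta w+\frac{c(m-1)}tw\Big)=O(r^2).
\end{align}
The second line is the difference of the equations for $v_r$ and $ct$, and its error is $O(r^2)$ in every $C^i$.

Let $K=\{|y'|\le b/2,\ \lambda/2\le t\le2\}$. For small $r$, the flow of $\pm\Xi$ carries each point of $K$, inside $K^*$ and in bounded time, to a point of $D_r$ with $t=3/2$. There $|w|\le a(r)$. The Jacobian of the flow is bounded above and below. So \eqref{eq-transport} gives $\|w\|_{L^2(K)}\le C(a(r)+e(r))$. The interior estimates for \eqref{eq-difference} then give the same bound for all derivatives of $w$ on compact subsets of the interior of $K$. This proves \eqref{eq-C3}.

The set $\lambda D_{\lambda r}$ differs by $o(1)$ from $\{|y'|\le\lambda b,\ \lambda\le t\le2\lambda\}$, so it lies in $K'$. Hence
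\begin{equation}\label{eq-rough}
a(\lambda r)\le C(a(r)+e(r)).
\end{equation}
Suppose that \eqref{eq-improve} fails. Then there are $r_i\to0$ with $a(\lambda r_i)>\frac12a(r_i)+ie(r_i)$. By \eqref{eq-rough}, $e(r_i)/a(r_i)\to0$. A subsequence of $w/a(r_i)$ converges smoothly in the interior of $K$ to a function $\psi$. By \eqref{eq-transport}, $\psi$ does not depend on $t$. Since $|\psi|\le1$ for $1<t<2$, we have $|\psi|\le1$ everywhere. With $\omega=y''/t$, equation \eqref{eq-difference} gives
\[
t^2\Delta_{y'}\psi+\Delta_\omega\psi+(m-1)\psi=0.
\]
This holds for an interval of values of $t$. Hence $\Delta_{y'}\psi=0$ and $\Delta_\omega\psi=-(m-1)\psi$. It follows that
\[
\psi=\omega\cdot f(y'),\quad\text{where }f:\{|y'|<b/2\}\to\R^m\text{ is harmonic and }|f|\le1.
\]
If $m=1$, then $\omega$ is constant and the same formula holds.

Let $L$ be the first order Taylor polynomial of $f$ at $0$. Then $|f-L|\le C_0\lambda^2$ for $|y'|\le\lambda b$, where $C_0$ depends only on $n$. The plane $\Pi=\{y''=-a(r_i)L(y')/c\}$ satisfies
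\[
c\dist(y,\Pi)=ct+a(r_i)\,\omega\cdot L(y')+O(a(r_i)^2)\quad\text{in }K'.
\]
Using $\lambda^{-1}\Pi$ in the definition of $a(\lambda r_i)$, we obtain $a(\lambda r_i)\le(C_0\lambda+o(1))a(r_i)$. This is a contradiction if $\lambda$ is chosen with $C_0\lambda<1/2$.
\end{proof}

Iterating \eqref{eq-improve} and using Young's inequality, we obtain
\begin{equation}\label{eq-sum}
\sum_j\big(a(\lambda^j)+e(\lambda^j)\big)^2<\infty\quad\text{for every }b\geq1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-ray}]
By Proposition \ref{prop-curvature}, \eqref{eq-regular} implies \eqref{eq-scalar}. Assume \eqref{eq-scalar}. By Lemma \ref{lemma-landing}, $c=c_k$, and the ray has type $k$ and an endpoint. In particular $\hRic$ is bounded on each $N_R(\gamma)$.

The Ricci tensor of $X_k$ is parallel. So \eqref{eq-C3} gives $|\hn\hRic|_{\hat g}\le C(a(r)+e(r))$ on the set $\exp_\xi(rK')$, which has bounded $\hat g$-volume. Given $R$, these sets with $r=\lambda^j$ cover $N_R(\gamma)$ outside a compact subset of $\Omega$, if $b$ is large. Indeed, for $x\in N_R(\gamma)$ near $\xi$, choose $j$ with $\lambda^{j+1}\le v(x)/c\le\lambda^j$ and use \eqref{eq-qualitative}. Now \eqref{eq-sum} gives \eqref{eq-regular}.

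Finally, the dilations of $\Omega$ eventually contain each compact subset of $V_r$. Since $d\le Cv$, \eqref{eq-qualitative} also shows that each point of a bounded part of $\Pi_r$ is within $o(1)$ of the dilations of $F$. So the rescaled function $d$ is $\dist(\cdot,\Pi_r)+o(1)$ on compact subsets of $V_r$, and $v/d\to c_k$ in $N_R(\gamma)$.
\end{proof}

We record the form of these estimates that is needed in Section \ref{sec-arbitrary}. For $k$-dimensional subspaces $P,P'$ tangent to $M$, let $\angle(P,P')$ be the norm of the difference of their orthogonal projections in $\R^N$. If $k=n-1$, each subspace comes with a side, and we add the distance between the corresponding unit normals.

\begin{corollary}\label{cor-planes}
Let $\xi\in\mathcal R_k$ and $r_j=\lambda^j$. For all large $j$ there are subspaces $P_j\subset T_\xi M$ and numbers $\alpha_j\ge r_j$ with $\sum\alpha_j^2<\infty$ and $\angle(P_j,P_{j+1})\le\alpha_j$, such that the following holds. In coordinates adapted to $P_j$, and on the chosen side if $k=n-1$, the set
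\[
Q_j=\exp_\xi\{|y'|<r_j,\ r_{j+1}<|y''|<\tfrac54r_j\}
\]
lies in $\Omega$, and $|v(\exp_\xi y)-c_k\dist(y,P_j)|\le\alpha_jr_j$ on it.
\end{corollary}

\begin{proof}
Take $b=8$ and put $a_j=a(r_j)+e(r_j)$. By \eqref{eq-C3} and \eqref{eq-rough}, the distances to $\tilde\Pi_{r_j}$ and to $\lambda\tilde\Pi_{r_{j+1}}$ differ by at most $Ca_j$ on $\lambda D_{r_{j+1}}$. By Lemma \ref{lemma-planes}, the projections onto these planes differ by at most $Ca_j$ near $0$. Since $\dist(0,r_j\tilde\Pi_{r_j})\to0$, summation gives
\[
\dist(0,\tilde\Pi_{r_j})\le C\sum_{i\ge j}\lambda^{i-j}a_i.
\]
Let $\alpha_j$ be a large multiple of the last sum. It is square summable by \eqref{eq-sum}. Let $P_j$ be the subspace parallel to $\tilde\Pi_{r_j}$. The assertions follow from \eqref{eq-C3}.
\end{proof}

\section{Integral estimates}\label{sec-integral}

In this section we estimate solutions near uniformly rectifiable sets, and prove Theorems \ref{thm-UR} and \ref{thm-area}.

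Let $k$ be an integer as in \eqref{eq-k}, and put $p=|\nabla v|^2-c_k^2$. Let $E\subset M$ be a compact uniformly rectifiable set of dimension $k$, and $\delta=\dist(\cdot,E)$. We do not assume that $E\subset F$. Take a Whitney cover of $M\setminus E$ by balls $W=B(x_W,\ell_W)$, with $\ell_W=\delta(x_W)/100$ and with the balls $\frac15W$ disjoint. Let $\varphi_W\in C_0^\infty(2W)$ be a partition of unity with $|\nabla^i\varphi_W|\le C_i\ell_W^{-i}$. Two balls are \emph{neighbors} if $4W\cap4W'\ne\emptyset$. Let $\xi_W\in E$ be a point nearest to $x_W$. For a closed set $T\subset E$ and $\Theta\ge10^3$, put
\[
\W(T,\Theta,r)=\{W:\ \ell_W<r,\ \dist(x_W,T)<\Theta\ell_W\}.
\]

\begin{prop}\label{prop-energy}
Let $T$ lie in a closed ball of radius $3r$, where $r$ is small in terms of $E$, $(M,g)$ and $\Theta$. Let $\W\subset\W(T,\Theta,r)$ contain, with each ball, all its neighbors in $\W(T,\Theta,r)$. Suppose that $4W\subset\Omega$ and $\Lambda^{-1}\delta\le v\le\Lambda\delta$ on $4W$ for all $W\in\W$. Then
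\begin{equation}\label{eq-energy}
\sum_{W\in\W}\ell_W^k\sup_W\big(p^2+|\hn\hRic|_{\hat g}^2\big)\le Cr^k,
\end{equation}
where $C$ depends only on $(M,g)$, $E$, $\Theta$ and $\Lambda$.
\end{prop}

\begin{proof}
Call a family of Whitney balls \emph{negligible} if $\sum\ell_W^k\le Cr^k$ over it. By the interior estimates each supremum in \eqref{eq-energy} is bounded, so negligible subfamilies may be ignored.

\textit{Step 1. Selection of balls.} Fix a small $\varepsilon>0$. Call $W$ flat if $(\xi_W,20\delta(x_W))$ is $\varepsilon$-flat. By Theorem \ref{thm-DS}, the members of $\W$ that are not flat form a negligible family. Given $\rho\in(0,r)$, let $\W_0$ be the finite family of flat $W\in\W$ with $\ell_W>\rho$. For $i=1,2$, let $\W_i$ consist of the balls all of whose neighbors lie in $\W_{i-1}$. All constants below are independent of $\rho$.

We claim that $\W_0\setminus\W_2$ is negligible. It suffices to show this for the balls $W\notin\W_0$ with a neighbor in $\W_0$. Such a ball is not flat, or has $\ell_W\approx\rho$, or has $\ell_W\approx r$, or satisfies
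\[
\Theta\ell_W\le\dist(x_W,T)\le2\Theta\ell_W.
\]
The second and third families are negligible by Ahlfors regularity. For a ball of the last family, $\dist(\cdot,T)\approx\Theta\ell_W$ on $E\cap B(\xi_W,\ell_W)$. So these sets have bounded overlap. They have measure comparable to $\ell_W^k$ and lie in a ball of radius $Cr$. This proves the claim.

\textit{Step 2. An approximate solution.} Let $\Pi_W$ be a minimizing plane for $\beta_E(\xi_W,10\delta(x_W))$. Let $\beta_W$ be $\ell_W$ plus the sum of these numbers over $W$ and its neighbors. By Theorem \ref{thm-DS},
\begin{equation}\label{eq-beta}
\sum_{W\in\W_0}\beta_W^2\ell_W^k\le Cr^k.
\end{equation}
Put $v_W=c_k\dist(\cdot,\Pi_W)$. We use Remark \ref{rmk-simplex} three times. For flat $W$, it shows that $v_W\approx\delta$ on $4W$. It shows that the planes of neighbors differ by $O(\beta_W\ell_W)$ near $W$. It also shows that, near $W$, the plane $\Pi_W$ is within $O(\beta_W\ell_W)$ of $\xi_W+T_{\xi_W}M$.

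Put $v_0=\sum_{W\in\W_0}\varphi_Wv_W$ and $g_0=v_0^{-2}g$. Let $W\in\W_1$. In normal coordinates rescaled by $\ell_W$, the pair $(g,v_0)$ on $4W$ then differs by $O(\beta_W)$, in every $C^i$, from the Euclidean metric and a model solution $c_k\dist(\cdot,\Pi)$. The function $\dist(\cdot,\Pi)^k$ is harmonic on $X_k$, since $t^k$ is harmonic on the upper half space $\mathbb H^{k+1}$. Therefore
\begin{equation}\label{eq-approx}
S_{g_0}=-n(n-1)+O(\beta_W),\qquad\Delta_{g_0}v_0^k=O(\beta_W)v_0^k\quad\text{on }4W.
\end{equation}

\textit{Step 3. The estimate.} On these balls, $z=(v_0/v)^{\frac{n-2}2}$ is bounded above and below, and $\hat g=z^{\frac4{n-2}}g_0$. Put $\beta=\sum_{\W_1}\beta_W\mathbf 1_{4W}$. By \eqref{eq-approx},
\begin{equation}\label{eq-z}
\Delta_{g_0}z=\tfrac14n(n-2)\big(z^{\frac{n+2}{n-2}}-z\big)+O(\beta).
\end{equation}
Hence $\Delta_{g_0}(z-1)^2\ge c_0(z-1)^2-C\beta^2$ for some $c_0>0$. Let $\chi=\sum_{W\in\W_1}\varphi_W$. Multiplying by $\chi v_0^k$ and integrating by parts, we get
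\[
c_0\int(z-1)^2\chi v_0^k\,dV_{g_0}\le\int(z-1)^2\Delta_{g_0}(\chi v_0^k)\,dV_{g_0}+C\int\beta^2\chi v_0^k\,dV_{g_0}.
\]
The last term is at most $Cr^k$ by \eqref{eq-beta}. We have $\chi=1$ on $4W$ for $W\in\W_2$. So the terms with a derivative on $\chi$ are at most $Cr^k$ by Step 1. By \eqref{eq-approx} and the boundedness of $z$, the remaining integrand is at most
\[
C\beta|z-1|\chi v_0^k\le\big(\tfrac12c_0(z-1)^2+C\beta^2\big)\chi v_0^k.
\]
Absorbing the first term, we conclude that
\[
\sum_{W\in\W_2}\ell_W^k\int_{4W}(z-1)^2\,dV_{g_0}\le Cr^k.
\]
We may regard \eqref{eq-z} as a linear equation for $z-1$. After rescaling, its coefficients are bounded, and its error term is $O(\beta_W)$, in every $C^i$. Hence the rescaled $C^3(W)$-norm of $z-1$ is at most $C(\|z-1\|_{L^2(4W,g_0)}+\beta_W)$. Since $p$ and $\hn\hRic$ vanish for the model, they obey the same bound on $W$. This proves \eqref{eq-energy} for the sum over $\W_2$. Adding the negligible families and letting $\rho\to0$ completes the proof.
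\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-UR}]
By Lemma \ref{lemma-bounds}(b), $u\ge C^{-1}d^{-\frac{n-2}2}$ near $F$. So $u>0$ by the strong maximum principle, and $v\approx d$ in $\Omega$. In particular $\hat g$ is complete.

Assume (i). Apply Proposition \ref{prop-energy} with $E=F$, $T=F\cap\overline{B(\xi,3r)}$ and $\W=\W(T,10^3,r)$. These balls cover $B(\xi,r)\cap\Omega$. This gives (ii) and (iii) for small $r$, and a covering argument gives them for all $r<1$.

Assume (ii) or (iii). Suppose that $\xi_j\in F$ and $r_j<1/j$ satisfy
\begin{equation}\label{eq-small}
\int_{B(\xi_j,jr_j)\cap\{d>r_j/j\}}\mathcal E\,d^{-n}\,dV_g<\frac1j.
\end{equation}
Rescale by $r_j$ in normal coordinates at $\xi_j$. Along a subsequence, $F$ converges locally in the Hausdorff distance to a closed set $F_\infty$, which is Ahlfors $k$-regular at all scales. Also, $v$ converges smoothly off $F_\infty$ to a Euclidean solution $v_\infty\approx\dist(\cdot,F_\infty)$. Its metric is complete, and $\mathcal E=0$ for it. By Lemma \ref{lemma-rigid}, each component of $\R^n\setminus F_\infty$ is the complement of a plane of codimension at least two, a half space, or a ball.

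No component is a ball. Otherwise all components are balls or half spaces, so only countably many points of the boundary of this ball lie on the boundary of another component. Since $k\le n-1$, almost every vertical line meets $F_\infty$ in a locally finite set. Where such a line leaves the ball, it immediately enters another component. This is a contradiction. Since $F_\infty$ has empty interior, it follows that $F_\infty$ is a plane, necessarily of dimension $k$.

Consequently, for each $\varepsilon>0$ there is $j$ such that \eqref{eq-small} fails at every pair $(\xi,r)$ with $r<1/j$ that is not $\varepsilon$-flat. If $k$ is not an integer, we regard no pair as flat. By Fubini's theorem and \eqref{eq-carleson}, the left side of \eqref{eq-small}, for fixed $j$, is a Carleson function of $(\xi,r)$. So the indicator function of the pairs that are not $\varepsilon$-flat is Carleson. The constant $1$ is not Carleson, so $k$ is an integer. Theorem \ref{thm-DS} gives (i).
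\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-area}]
Here $p=|\nabla v|^2-1$ and $\Delta v=np/(2v)$. We may assume that $\int p^2/v<\infty$. For $\rho>0$, define $h$ by $h(0)=h'(0)=0$ and $h''=\rho^{-1}\mathbf 1_{(\rho,2\rho)}$. The vector field
\[
h(v)\big(\Delta v\,\nabla v-\tfrac12\nabla p\big)+h'(v)\big(\tfrac12p-1\big)\nabla v
\]
is Lipschitz and has compact support in $\Omega$. Its divergence is
\[
h\big((\Delta v)^2-|\nabla^2v|^2\big)+\tfrac32h'p\Delta v-h''\big(1+\tfrac12p-\tfrac12p^2\big).
\]
Integrating, we obtain
\[
\int h|\nabla_0^2v|^2+\int h''\frac{1+|\nabla v|^2}2=\int p^2\Big(\frac{n(n-1)h}{4v^2}+\frac{3nh'}{4v}+\frac{h''}2\Big).
\]
Let $\rho\to0$. We have $h\le v$, $h'\le1$ and $h''\le2/v$, so the right side tends to $\frac{n(n+2)}4\int p^2/v$ by dominated convergence. The first term on the left tends to $\int v|\nabla_0^2v|^2$. By the coarea formula, the second is at least $\rho^{-1}\int_\rho^{2\rho}\Per(\{v>t\})\,dt$. The inequality follows from the lower semicontinuity of the perimeter.

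If $\partial\Omega$ is smooth, then $v=d+O(d^2)$ and $|\nabla v|=1+O(d)$ by \cite{ACF,Maz}. So the second term tends to $\Per(\Omega)$, and equality holds. Finally, if $\nabla_0^2v=0$, then $v=a_0+a_1\cdot x+a_2|x|^2$, and the bounded domain $\Omega$ is a ball.
\end{proof}

\section{Domains with arbitrary boundaries}\label{sec-arbitrary}

In this section we compare $\mathcal R_k$ with the set $\mathcal C_k$ of cone points and prove Theorem \ref{thm-main}. The integer $k$ satisfies \eqref{eq-k}.

\begin{prop}\label{prop-forward}
$\HH^k$-almost every $\xi\in\mathcal C_k$ is a $k$-tangent point at which \eqref{eq-tangent-approx} holds and the short normal segments in $V$ are regular rays of type $k$.
\end{prop}

\begin{proof}
Let $T$ be one of the sets of Lemma \ref{lemma-cone}, which we may take to be small. Let $E$ be the part of its Lipschitz graph over a closed cube whose interior contains the projection of $T$. Then $E$ is uniformly rectifiable. We use the Whitney balls of $E$, and only those above the graph if $k=n-1$.

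Let $\xi\in T$ be a point where the conclusions of Lemma \ref{lemma-cone} hold. Apply Lemma \ref{lemma-bounds}(b) to a multiple of $\HH^k$ on $T\cap B(\xi,r)$, for all small $r$. Since $v$ is bounded, we get
\begin{equation}\label{eq-upper}
v\le C_\xi\dist(\cdot,\xi)\quad\text{in }\Omega.
\end{equation}
Fix an integer $\Theta\ge10^3$. The dilations of $E$ about $\xi$ converge to $\Pi$, and \eqref{eq-cone} holds for every $\theta$. So each sufficiently small ball $W$ with $\dist(x_W,\xi)<\Theta\ell_W$ satisfies $50W\subset\Omega$. By Lemma \ref{lemma-bounds}(a) and \eqref{eq-upper}, $v\approx\delta$ on $4W$.

Thus almost all of $T$ is covered by the closed sets
\[
T_i=\{\xi\in T:\ 4W\subset\Omega\text{ and }\delta/i\le v\le i\delta\text{ on }4W,\text{ for all }W\in\W(\{\xi\},\Theta,1/i)\}.
\]
Divide $T_i$ into finitely many small closed pieces and apply Proposition \ref{prop-energy} to each of them. For each $W$, the points $\xi\in E$ with $\dist(x_W,\xi)<\Theta\ell_W$ have measure at most $C\ell_W^k$. So, for small $r$,
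\[
\int_{T_i}\ \sum_{W\in\W(\{\xi\},\Theta,r)}\sup_Wp^2\ d\HH^k(\xi)<\infty.
\]
These balls have bounded $\hat g$-volume, and $i$ and $\Theta$ are arbitrary. Hence, for almost every $\xi\in T$, the function $p^2$ is $dV_{\hat g}$-integrable near $\xi$ over each of the cones \eqref{eq-cone}.

Fix such a point. The functions $v_r(y)=v(\exp_\xi ry)/r$ are bounded above and below on compact subsets of $V$. Any limit $v_\infty$ as $r\to0$ is a positive Euclidean solution in $V$, with $|\nabla v_\infty|=c_k$ and $v_\infty\le C_\xi|y|$. The computation in Lemma \ref{lemma-rigid}(a) does not use completeness, and gives $v_\infty=c_k\dist(\cdot,\Pi')$ for a $k$-plane $\Pi'$. This plane contains $0$ and does not meet $V$, so $\Pi'=\Pi$. This proves \eqref{eq-tangent-approx}, with convergence of all rescaled derivatives.

Let $\gamma$ be a short normal segment in $V$, directed towards $\xi$. On it $v\approx\dist(\cdot,\xi)$. By \eqref{eq-upper}, $\log\dist(\cdot,\xi)$ is Lipschitz for $\hat g$ on all of $\Omega$. Hence $\gamma$ is a ray. The limit metric on $V$ is complete, so each $N_R(\gamma)$ lies in the union of one of the cones \eqref{eq-cone} and a compact subset of $\Omega$. Therefore \eqref{eq-scalar} holds with $c=c_k$. By Theorem \ref{thm-ray}, $\gamma$ is regular of type $k$.
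\end{proof}

\begin{prop}\label{prop-converse}
We have $\HH^k(\mathcal R_k\setminus\mathcal C_k)=0$.
\end{prop}

\begin{proof}
For each $\xi\in\mathcal R_k$ fix $P_j(\xi)$, $\alpha_j(\xi)$ and $Q_j(\xi)$ as in Corollary \ref{cor-planes}. Recall that $r_j=\lambda^j$ does not depend on $\xi$. Let $\varepsilon_0>0$ be a small constant depending only on $M$. Then $\mathcal R_k$ is a countable union of sets $\mathcal R$, each with an index $j_0$, such that the corollary holds for all $j\ge j_0$ and
\begin{equation}\label{eq-piece}
\sum_{j\ge j_0}\alpha_j(\xi)^2\le\varepsilon_0^2,\qquad\angle(P_{j_0}(\xi),P_{j_0}(\eta))\le\varepsilon_0\quad\text{for }\xi,\eta\in\mathcal R.
\end{equation}
We fix one such set.

\textit{Step 1. Compatibility of the planes.} We claim that, if $\xi,\eta\in\mathcal R$, $j\ge j_0$ and $|\xi-\eta|<r_j/10$, then
\begin{equation}\label{eq-coherent}
\angle(P_j(\xi),P_j(\eta))+r_j^{-1}\dist(\eta-\xi,P_j(\xi))\le C_1(\alpha_j(\xi)+\alpha_j(\eta)),
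\end{equation}
where $C_1$ depends only on $M$.

Suppose first that $\angle(P_j(\xi),P_j(\eta))\le1/100$. Then $Q_j(\xi)\cap Q_j(\eta)$ contains the ball of radius $r_j/10$ about $\exp_\xi(\frac34r_j\omega)$, where $\omega$ is a unit normal to $P_j(\xi)$, on the chosen side if $k=n-1$. On this ball $v$ is approximated by both models. On the scale $r_j$, the map $\exp_\xi^{-1}\circ\exp_\eta$ differs from an affine isometry by $O(r_j^2)$, and $r_j\le\alpha_j$. So Lemma \ref{lemma-planes} gives \eqref{eq-coherent}.

The hypothesis on the angle holds for $j=j_0$ by \eqref{eq-piece}. If \eqref{eq-coherent} holds for $j$, then the angle for $j+1$ is at most $(2C_1+2)\varepsilon_0\le1/100$. The claim follows by induction.

\textit{Step 2. Measurability.} The sequences $(\xi,(P_j(\xi),\alpha_j(\xi))_{j\ge j_0})$, $\xi\in\mathcal R$, lie in a compact metrizable product space. Take their closure. The properties \eqref{eq-piece}, \eqref{eq-coherent}, $\angle(P_j,P_{j+1})\le\alpha_j$ and $Q_j\subset\Omega$ persist; the last does because a point of the limit set $Q_j$ belongs to the approximating sets. The projection of the closure onto $\overline{\mathcal R}\subset\partial\Omega$ is a continuous surjection of compact metrizable spaces, so it has a Borel section. We may thus assume that $\mathcal R$ is compact, and that $P_j$ and $\alpha_j$ are Borel functions with these four properties.

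\textit{Step 3. Convergence of the planes.} Suppose that the Borel set $\mathcal R\setminus\mathcal C_k$ has positive $\HH^k$-measure. By the theorems of Besicovitch--Davies and Egorov, it contains a compact set $E$ on which $\alpha_j\to0$ uniformly, such that $\mu=\HH^k|_E$ is nonzero and $\mu(B(x,r))\le Cr^k$ for all balls. For $r_{j+1}\le10r<r_j$, \eqref{eq-coherent} gives
\[
\beta_E(\xi,r)^2\le Cr_j^{-k}\int_{B(\xi,r_j)}\big(\alpha_j(\xi)^2+\alpha_j(\eta)^2\big)\,d\mu(\eta).
\]
By Fubini's theorem and \eqref{eq-piece},
\[
\int_E\int_0^{r_{j_0}/10}\beta_E(\xi,r)^2\,\frac{dr}r\,d\mu(\xi)\le C\int_E\sum_{j\geq j_0}\alpha_j^2\,d\mu<\infty.
\]
By Theorem \ref{thm-AT}, $E$ is rectifiable. Choose $\xi\in E$ at which the dilations of $\mu$ converge to $\HH^k$ on a $k$-plane $\Pi$. By \eqref{eq-coherent}, $E\cap B(\xi,r_j/10)$ lies within $o(r_j)$ of $\xi+P_j(\xi)$. Hence $P_j(\xi)\to\Pi$. If $k=n-1$ the sides converge as well, because $\angle(P_j,P_{j+1})\to0$. So $\bigcup_jQ_j(\xi)\subset\Omega$ contains the image under $\exp_\xi$ of all small $y$ with $|y'|<|y''|/4$ in one component of $T_\xi M\setminus\Pi$. Thus $\xi\in\mathcal C_k$, a contradiction.
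\end{proof}

The main theorem now follows.

\begin{proof}[Proof of Theorem \ref{thm-main}]
We have $\mathcal T_k\subset\mathcal C_k$. By Lemma \ref{lemma-cone}, $\mathcal C_k$ is countably $k$-rectifiable and $\HH^k(\mathcal C_k\setminus\mathcal T_k)=0$. So Proposition \ref{prop-converse} gives $\HH^k(\mathcal R_k\setminus\mathcal T_k)=0$. Proposition \ref{prop-forward} gives $\HH^k(\mathcal T_k\setminus\mathcal R_k)=0$ and the remaining assertions.
\end{proof}

\begin{remark}\label{rmk-snowflake}
The integrability in \eqref{eq-regular} cannot be omitted. Take a closed von Koch curve whose angles $\theta_j$ at the $j$th stage satisfy $\theta_j\to0$ and $\sum\theta_j^2=\infty$. All its blow-ups are lines, and by \cite{BJ} its tangent points have zero length. Rotating its interior about a disjoint axis gives a domain $\Omega\subset\R^n$ with $\HH^{n-1}(\mathcal T_{n-1})=0$. Here $v\approx d$, and all blow-ups of $\Omega$ are half spaces, in which the solution is unique \cite{HJS}. So $\hat g$ converges to $\mathbb H^n$ uniformly at infinity, and every ray has type $n-1$. Nevertheless $\HH^{n-1}(\mathcal R_{n-1})=0$ by Theorem \ref{thm-main}.
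\end{remark}

\end{document}
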